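\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{\Large\bf Generators of compact open subgroups of universal groups, and lattices with dense projections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $T_d$ be the regular tree of degree $d\ge3$. The universal group $U(F)$ of a permutation group $F<\Sym_d$, introduced in \cite{BM1}, consists of the automorphisms of $T_d$ whose local permutations all lie in $F$. Burger and Mozes ask in \cite{BM3} for which $F$ there are a compactly generated locally compact group $G'$ and a cocompact lattice in $U(F)\times G'$ that projects densely to $U(F)$. They note that the compact open subgroups of $U(F)$ must then be finitely generated, and they decide when this happens by way of a theorem on iterated wreath products. We sharpen that theorem to an exact count of generators, and use the sharper form to answer the question: the necessary condition is also sufficient.

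\medskip
For a profinite group $K$, generation always means topological generation. We write $\delta(K)$ for the least number of generators, and $p_k(K)$ for the probability that $k$ independent Haar random elements generate $K$. Let $L$ be a permutation group of a non-empty finite set $D$, let $L_n=L\wr\dots\wr L$ act on $D^n$, and let $L_\infty=\varprojlim L_n$ act on the rooted tree of words over $D$. The main theorem of \cite{BM3} says that a non-trivial $L_\infty$ is finitely generated exactly when $L$ is perfect and has no fixed point, and that then $p_k(L_\infty)>0$ for large $k$. It turns out that everything is decided by the finite group $L_2=L\wr L$.

\begin{theorem}\label{A}
Let $L<\Sym(D)$ be perfect and without fixed points.
\begin{itemize}
\item[\rm a)] A subgroup $H<L_\infty$ is dense if and only if, for every word $v$, the stabilizer $H_v$ induces all of $L_2$ on the two levels below $v$.
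\item[\rm b)] For every $k\ge\delta(L)$,
\[
p_k(L_\infty)=p_k(L)\prod_{n\ge0}\ \prod_{\cO\subset D^n}
\frac{p_{1+(k-1)|\cO|}(L_2)}{p_{1+(k-1)|\cO|}(L)},
\]
where $\cO$ runs over the orbits of $L_\infty$ in $D^n$.
\item[\rm c)] $\delta(L_\infty)=\delta(L_2)$, and $p_k(L_\infty)>0$ if and only if $k\ge\delta(L_2)$.
\end{itemize}
\end{theorem}

Call $F<\Sym_d$ \emph{admissible} if the point stabilizers $F_1,\dots,F_d$ are perfect and pairwise distinct. For transitive $F$ this is the condition of \cite[Corollary 0.2]{BM3}: $F_1$ is perfect and fixes no second point. An intransitive example is $\Alt_6<\Sym_7$. We leave aside the groups $F$ that act freely, since for them $U(F)$ is discrete.

\begin{theorem}\label{B}
If $F<\Sym_d$ does not act freely, the following are equivalent.
\begin{itemize}
\item[\rm a)] $F$ is admissible.
\item[\rm b)] Some compact open subgroup of $U(F)$ is finitely generated.
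\item[\rm c)] Every compact open subgroup $K<U(F)$ is finitely generated, and $p_k(K)>0$ for all $k\ge\max(2,\delta(K))$.
\item[\rm d)] For some locally finite regular tree $T'$, there is a torsion-free cocompact lattice in $U(F)\times\Aut T'$ that projects densely to $U(F)$.
\item[\rm e)] For some compactly generated locally compact group $G'$, there is a cocompact lattice in $U(F)\times G'$ that projects densely to $U(F)$.
\end{itemize}
If $F$ is transitive and admissible, a vertex stabilizer in $U(F)$ needs exactly as many generators as the finite group it induces on the ball of radius $2$.
\end{theorem}

The equivalence of b)--e) holds for every unimodular cocompact group of tree automorphisms defined by conditions on balls of a fixed radius; see Theorem \ref{general}. One can also prescribe the second factor.

\begin{theorem}\label{C}
Let $F<\Sym_d$ be transitive and $F'<\Sym_m$ primitive, neither of them regular. Then $U(F)\times U(F')$ contains a cocompact lattice with dense projections to both factors if and only if $F$ and $F'$ are admissible.
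\end{theorem}

For two primitive groups the condition is just that their point stabilizers be perfect. So all pairs $(\Alt_d,\Alt_m)$ with $d,m\ge6$ occur. We do not know whether the transitivity and primitivity assumptions in Theorem \ref{C} can be dropped.

\medskip
Iterated wreath products of transitive non-abelian simple groups are generated by two elements with positive probability, by Bhattacharjee \cite{Bh} and Quick \cite{Qu}. Finite generation for sequences of transitive groups was settled by Bondarenko \cite{Bo} and by Detomi and Lucchini \cite{DL}, who also give upper bounds for the number of generators. Level-transitive self-similar groups of finite type were treated in \cite{BS}. For all the groups considered here, the passage from finite generation to $p_k>0$ for \emph{some} $k$ also follows from \cite{BPS}; the new point is the exact threshold. Lattices as in Theorem \ref{C} were constructed for alternating groups and for some other particular local actions in \cite{BM2,Rat,Rad}.

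\medskip
Two remarks concern the necessity of the hypotheses.
\begin{itemize}
\item[a)] In Theorem \ref{A} one cannot replace $L_2$ by $L$. The subgroup of $L_\infty$ acting letter by letter through a single element of $L$ is finite, and the subgroup acting through one element of $L$ on each level is proper, although its vertex stabilizers all induce $L$. If $L=\Alt_5$ acts on $j$ copies of five points, then $\delta(L)=2$. But $L_2$ contains $\Alt_5^{5j}$ with index $60$, so $\delta(L_2)\to\infty$ with $j$.
\item[b)] We recall the observation of \cite{BM3}. Let $\Gamma<G\times G'$ be a cocompact lattice that projects densely to $G$, with $G'$ compactly generated, and let $K<G$ be compact open. Then $\Gamma\cap(K\times G')$ is a cocompact lattice in a compactly generated group. It is therefore finitely generated, and it projects densely to $K$.
\end{itemize}

The paper is organized as follows. Section 1 contains two lemmas on finite groups. In Section 2 we prove a local criterion for a subgroup to be dense. It replaces the classification of maximal subgroups in \cite{BM3} and leads to Theorem \ref{A}. In Section 3 the criterion is used to show that density in $U(F)$ can be tested on balls of bounded radius, which gives Theorem \ref{B}. Section 4 contains the construction for Theorem \ref{C}. Only that section depends on the classification of finite simple groups, through \cite{EG}.

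\section{Two lemmas on finite groups}

For $J\triangleleft E$ with $p_k(E/J)>0$, put $p_k(E|J)=p_k(E)/p_k(E/J)$. The first lemma is due to Gasch\"utz \cite{Ga}.

\begin{lemma}\label{gas}
Let $E$ be finite, let $x_1,\dots,x_k$ generate $E$ modulo $J\triangleleft E$, and let $b_1,\dots,b_k$ be independent and uniform in $J$. The elements $x_ib_i$ generate $E$ with probability $p_k(E|J)$, and $p_k(E|J)\ge1-2^{|E|-k}$.
\end{lemma}

\begin{proof}
Every choice of the $b_i$ generates a subgroup $M$ with $MJ=E$. By induction on $|E|$, the number of choices that generate a given proper such $M$ does not depend on the $x_i$. The same then holds for $M=E$, and averaging over the $x_i$ gives the formula. All $x_ib_i$ lie in a given proper $M$ with probability $[E:M]^{-k}\le2^{-k}$, and there are at most $2^{|E|}$ subgroups.
\end{proof}

Call a closed normal subgroup $J$ of a profinite group $R$ \emph{small} if it lies in every maximal proper open normal subgroup. Equivalently, no proper closed normal subgroup $M$ satisfies $MJ=R$. Smallness passes to quotients.

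\begin{lemma}\label{goursat}
Let $R_1,\dots,R_q$ be finite groups with small normal subgroups $J_i$. If $K<\prod R_i$ surjects onto each $R_i$ and onto $\prod R_i/J_i$, then $K=\prod R_i$.
\end{lemma}

\begin{proof}
By induction $K$ surjects onto $R'=\prod_{i<q}R_i$. If $K\ne R'\times R_q$, Goursat's lemma gives a simple group $S$ and surjections $\varphi\colon R'\to S$, $\psi\colon R_q\to S$ that agree on $K$. Each $\varphi(R_i)$ is normal in $S$, so it is trivial or equal to $S$. In both cases $\varphi(J_i)$ is trivial, and so is $\psi(J_q)$. Thus the image of $K$ in $\prod R_i/J_i$ lies in the proper subgroup $\{\varphi=\psi\}$, a contradiction.
\end{proof}

\section{Generating groups that act on rooted trees}

Let $\cT$ be a rooted tree of bounded degree, with levels $S_n$. Write $|v|$ for the level of $v$, $\cT_v$ for the subtree formed by $v$ and its descendants, and $\cT_v^j$ for the part of $\cT_v$ within distance $j$ of $v$. Let $W<\Aut\cT$ be closed, and let $W(n)$ be the subgroup fixing all vertices of level at most $n$.

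Fix integers $r,n_0\ge0$. Let $R_v$ consist of the elements of $W(|v|+r)$ that are trivial outside $\cT_v$, and put $R_v(j)=R_v\cap W(|v|+j)$. Then $gR_vg^{-1}=R_{gv}$ for $g\in W$, and $R_w<R_v$ for $w\in\cT_v$. Our standing assumption is that $W$ \emph{splits}:
\[
W(n+r)=\prod_{v\in S_n}R_v\qquad\text{for all }n\ge n_0 .
\]
For an integer $c\ge\max(r,1)$ we consider two conditions, each required for all $v$ with $|v|\ge n_0$.
\begin{itemize}
\item[(A)] $R_v(c)$ is small in $R_v$.
\item[(B)] $R_v$ moves every $w\in\cT_v$ at distance $c$ from $v$ for which $R_w\ne(e)$.
\end{itemize}
Both persist when $c$ is increased. Let $E_v$ be the group induced by the stabilizer $W_v$ on $\cT_v^{c+1}$, and let $J_v\triangleleft E_v$ be the subgroup induced by $R_v(c)$. For an orbit $\cO$ put $k_\cO=1+(k-1)|\cO|$.

\begin{proposition}\label{main}
Let $W$ split, and let $n\ge n_0$.
\begin{itemize}
\item[\rm 1)] Assume {\rm(A)}, and let $H<W$ satisfy $HW(n+c)=W$. Then $HW(n+c+1)=W$ if and only if $H_v$ induces $E_v$ for every $v\in S_n$.
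\item[\rm 2)] Assume {\rm(A)}, and let $k\ge\delta(W/W(n+c))$. Then
\[
p_k\big(W/W(n+c+1)\big)=p_k\big(W/W(n+c)\big)\prod_{\cO\subset S_n}p_{k_\cO}(E_v|J_v),
\]
where $\cO$ runs over the $W$-orbits in $S_n$ and $v$ is any point of $\cO$.
\item[\rm 3)] Assume {\rm(A)} and {\rm(B)}. Then $W$ is finitely generated, and $p_k(W)>0$ for all $k\ge\max(2,\delta(W))$.
\item[\rm 4)] Assume that $W$ is finitely generated, and that the actions of the $R_v$ on $\cT_v$, for $|v|\ge n_0$, fall into finitely many isomorphism classes. Then {\rm(A)} and {\rm(B)} hold for some $c$.
\end{itemize}
\end{proposition}

Self-similar groups of finite type split, with a single class of $R_v$. For them, 3) and 4) characterize finite generation without the level-transitivity assumed in \cite{BS}.

\begin{proof}[Proof of 1)]
The condition is clearly necessary. For the converse, use bars for images modulo $W(n+c+1)$. Then $\bar R_v$ is a subgroup of $E_v$, and the image of $W(n+c)$ is $\prod_{v\in S_n}J_v$. Put $K=\bar H\cap\prod_{v\in S_n}\bar R_v$. Since $c\ge r$, the hypothesis on $H$ gives
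\[
K\cdot\prod J_v=\prod\bar R_v .
\]
The projection of $K$ to $\bar R_v$ is normalized by the group that $H_v$ induces, which is $E_v$. It is therefore a normal subgroup of $\bar R_v$ that supplements $J_v$, and by (A) it equals $\bar R_v$. Lemma \ref{goursat} gives $K=\prod\bar R_v$, so $\bar H=\bar W$.
\end{proof}

The next proof uses the independence of the sections of Schreier generators, an idea of Ab\'ert and Vir\'ag \cite{AV}; see also \cite{FR}.

\begin{proof}[Proof of 2)]
Fix $g_1,\dots,g_k\in\bar W$ that generate $\bar W$ modulo $\prod J_x$. Put $h_i=g_i\prod_{x\in S_n}b_{i,x}$, with the $b_{i,x}\in J_x$ independent and uniform, and let $H=\langle h_1,\dots,h_k\rangle$. We must show that $H=\bar W$ with probability equal to the stated product.

The groups $H$ and $W$ have the same orbits in $S_n$. Let $\cO\ni v$ be one of them, and form the Schreier graph with an edge $(i,x)$ from $x$ to $g_ix$ for each $i$ and each $x\in\cO$. On $\cT_x^{c+1}$ the element $h_i$ acts as $g_ib_{i,x}$. Choose a spanning tree and condition on the variables $b_{i,x}$ attached to its edges. Composition along the spanning tree gives isomorphisms $\theta_x\colon\cT_v^{c+1}\to\cT_x^{c+1}$. They are induced by elements of $H$ and depend on no other variables. By Schreier's lemma, the group induced by $H_v$ is generated by the elements
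\[
\big(\theta_{g_ix}^{-1}\,g_i\,\theta_x\big)\big(\theta_x^{-1}\,b_{i,x}\,\theta_x\big),
\]
where $(i,x)$ runs over the $k_\cO$ edges outside the spanning tree. The second factors are independent and uniform in $J_v$. The first factors are fixed, and they generate $E_v$ modulo $J_v$ because $H_v\prod J_x=\bar W_v$. By Lemma \ref{gas}, $H_v$ induces $E_v$ with probability $p_{k_\cO}(E_v|J_v)$.

This event is the same for all $v\in\cO$. The events for different orbits depend on disjoint sets of variables, so they are independent. Now apply 1).
\end{proof}

\begin{proof}[Proof of 3)]
The orders $|E_v|$ are bounded by a constant $C$. Orbits with $R_v=(e)$ contribute the factor $1$ in 2). Let $v\in S_n$ have $R_v\ne(e)$, and let $v_j$ be its ancestor of level $n_0+jc$. By (B), the stabilizer of $v_j$ moves $v_{j+1}$. The orbit of $v$ therefore has at least $m_n=2^{\lfloor(n-n_0)/c\rfloor}$ points. For $k\ge2$ we have $k_\cO\ge|\cO|$, so Lemma \ref{gas} gives
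\[
\sum_{n\ge n_0}\ \sum_{\cO\subset S_n}\big(1-p_{k_\cO}(E_v|J_v)\big)\le\sum_{n\ge n_0}|S_n|\,2^{C-m_n}<\infty .
\]
Since $p_k(W)=\lim_np_k(W/W(n))$, it follows that $p_k(W)>0$ as soon as $k\ge2$ and all the groups $W/W(n)$ are $k$-generated. By 2), they are all $k$-generated when $k\ge\max(C,|W/W(n_0+c)|)$. So $W$ is finitely generated, and they are all $k$-generated when $k\ge\delta(W)$.
\end{proof}

\begin{proof}[Proof of 4)]
Each $R_v$ with $|v|\ge n_0$ is a direct factor of an open subgroup of $W$. So there is $k$ such that all of them are $k$-generated. The finite simple quotients of $R_v$ have bounded order, because the degrees of $\cT$ are bounded. Hence $R_v$ has finitely many maximal open normal subgroups, and their intersection is open. As there are finitely many classes, (A) holds for some $c$.

Choose $h\ge1$ such that every non-trivial $R_v$ with $|v|\ge n_0$ acts non-trivially on $\cT_v^h$, and let $b$ bound the sizes of the sets $\cT_v^h$. Suppose that $R_v$ fixes a descendant $w$ at distance $qh$, with $R_w\ne(e)$. Let $v_j$ be the vertex at distance $jh$ from $v$ on the path to $w$. Then $R_v$ preserves each set $\cT_{v_j}^h$, $0\le j\le q$. There are at most $(b!)^k$ homomorphisms $R_v\to\Sym_b$, so the order of the group induced on the union of these sets is bounded independently of $q$. On the other hand, $R_{v_j}<R_v$ is non-trivial on $\cT^h_{v_j}$ and trivial on $\cT^h_{v_i}$ for $i<j$. So this order is at least $2^q$. Thus $q$ is bounded, and (B) holds for large $c$.
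\end{proof}

\begin{lemma}\label{perfect}
Let $W$ split with $r=0$. Suppose that for $|v|\ge n_0$ the group $R_v$ induces a perfect group on the children of $v$, and moves every descendant at distance $c$. Then {\rm(A)} and {\rm(B)} hold.
\end{lemma}

\begin{proof}
Only (A) needs proof. The quotients $R_w(j)/R_w(j+1)$ are products of perfect groups, so $[R_w,R_w]$ is dense in $R_w$ for $|w|\ge n_0$. Let $M\triangleleft R_v$ be closed with $MR_v(c)=R_v$, and let $w$ be a descendant of $v$ at distance $c$. Some $g\in M$ moves $w$. For $x,y\in R_w$, the element $gxg^{-1}\in R_{gw}$ commutes with $R_w$, so
\[
[x^{-1},y]=[gxg^{-1}x^{-1},y]\in M.
\]
Hence $M$ contains $\prod_wR_w=R_v(c)$, and $M=R_v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The group $W=L_\infty$ splits with $r=n_0=0$, and Lemma \ref{perfect} applies with $c=1$. We have $E_v=L_2$ and $E_v/J_v=L$ for every $v$. Assertion a) follows from Proposition \ref{main}, 1) by induction on $n$, and b) follows from 2). If $k\ge\delta(L_2)$, then $k\ge2$ and no factor in 2) vanishes, since $k_\cO\ge k$. So all $L_n$ are $k$-generated, $\delta(L_\infty)\le k$, and $p_k(L_\infty)>0$ by 3). The rest of c) holds because $L_2$ is a quotient of $L_\infty$.
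\end{proof}

\section{Dense projections of lattices}

Let $T$ be a locally finite tree, and write $B(x,q)$ for its closed balls. Following \cite{BEW}, a closed subgroup $G<\Aut T$ is \emph{$\ell$-closed} if it contains every automorphism that agrees on each ball of radius $\ell$ with some element of $G$. The group $U(F)$ is $1$-closed.

\begin{theorem}\label{general}
Let $G<\Aut T$ be $\ell$-closed for some $\ell\ge1$, with finitely many orbits of vertices. Then conditions {\rm b)} and {\rm c)} of Theorem \ref{B}, with $G$ in place of $U(F)$, are equivalent. If $G$ is unimodular, they are also equivalent to {\rm d)} and to {\rm e)}.
\end{theorem}

Unimodularity is necessary for d) and e), since a group with a lattice is unimodular. We first check that Section 2 applies.

\begin{lemma}\label{split}
Let $K<G$ be compact open, and root $T$ at a vertex or edge midpoint fixed by $K$. Then $K$ splits with $r=\ell-1$ and some $n_0$, with finitely many classes of $R_v$. For a vertex stabilizer one can take $n_0=1$.
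\end{lemma}

\begin{proof}
Choose $n_0$ so that $K$ contains all elements of $G$ that fix the levels up to $n_0$. In the case of a midpoint take $n_0\ge2$. Let $n\ge n_0$, $g\in K(n+\ell-1)$ and $v\in S_n$. Let $g_v$ equal $g$ on $\cT_v$ and the identity elsewhere. If $x\in\cT_v$, then $g$ fixes $B(x,\ell)\setminus\cT_v$, so $g_v=g$ on $B(x,\ell)$. If $x\notin\cT_v$, then $g$ fixes $B(x,\ell)\cap\cT_v$, so $g_v$ is trivial on $B(x,\ell)$. Thus $g_v\in G$, and hence $g_v\in R_v$. The group $R_v$ depends only on $G$ and the directed edge entering $v$, and $G$ has finitely many orbits of directed edges.
\end{proof}

The next lemma extends part of \cite[Proposition 3.3.1]{BM1}, which treats $U(F)$ for $2$-transitive $F$ with non-abelian simple point stabilizers.

\begin{lemma}\label{local}
Suppose that all vertex stabilizers $G_x$ satisfy {\rm(A)} with $n_0=1$ and the same $c$. Let $H<G$ have the same orbits of vertices as $G$, and suppose that $H_x$ and $G_x$ induce the same group on $B(x,c+1)$ for every $x$. Then $H$ is dense in $G$.
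\end{lemma}

\begin{proof}
Assume that $H_x$ and $G_x$ induce the same group on $B(x,n+c)$ for all $x$, where $n\ge1$. Root $T$ at any vertex $o$, let $v\in S_n$, and let $x$ be the neighbour of $o$ in the direction of $v$. The ball $B(x,n+c)$ contains $o$ and $\cT_v^{c+1}$. Any $g\in G$ fixing $o$ and $v$ fixes $x$. So it agrees on this ball with an element of $H_x$, which then fixes $o$ and $v$. Thus $H_o\cap H_v$ induces $E_v$. By Proposition \ref{main}, 1), the groups $H_o$ and $G_o$ induce the same group on $B(o,n+c+1)$. By induction $H_o$ is dense in $G_o$, and the lemma follows.
\end{proof}

Now let $G$ be unimodular. Bass and Kulkarni \cite[\S4]{BK} proved that a closed unimodular subgroup of $\Aut T$ with finitely many orbits contains a subgroup $\Lambda$ that acts freely, without inversions and with finitely many orbits. For $\Aut T_d$ the following lemma is in \cite{BK,LMZ}, and for $U(F)$ it is \cite[Proposition 6.9]{LR}. The proof adapts the Haar measure method of Woodhouse \cite{Wo}; see also \cite{Sh}.

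\begin{lemma}\label{comm}
The commensurator of $\Lambda$ in $G$ is dense in $G$.
\end{lemma}

\begin{proof}
Fix $q\ge\ell$. For an edge $\eps=\{u,v\}$ put $B(\eps)=B(u,q)\cap B(v,q)$. A \emph{pattern} at $v$, respectively at $\eps$, is the restriction of an element of $G$ to $B(v,q)$, respectively to $B(\eps)$. Let $w(v)$ and $w(\eps)$ be the Haar measures of the pointwise stabilizers of these sets. By unimodularity $w$ is $G$-invariant. It takes finitely many values, with rational ratios, so we may normalize them to be integers.

Consider the triples $(v,\varphi,i)$, where $\varphi$ is a pattern at $v$ and $1\le i\le w(v)$. The group $\Lambda\times\Lambda$ acts on them, with finitely many orbits, by
\[
(\lambda,\lambda')(v,\varphi,i)=(\lambda v,\lambda'\varphi\lambda^{-1},i).
\]
A pattern $\psi$ at $\eps=\{u,v\}$ extends to $w(\eps)/w(u)$ patterns at $u$. So exactly $w(\eps)$ triples over $u$ extend $\psi$, and the same number over $v$. Join these two sets by a perfect matching. This can be done equivariantly, because $\Lambda\times\Lambda$ acts freely on the pairs $(\eps,\psi)$.

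The resulting graph is a covering of $T$, so each component is a section $v\mapsto(v,\varphi_v,i_v)$. Adjacent patterns agree on their common domain. Hence the map $g\colon v\mapsto\varphi_v(v)$ agrees with $\varphi_v$ on $B(v,q)$ for every $v$. It is therefore an automorphism of $T$, and it lies in $G$. The stabilizer of the component has finitely many orbits on it, and its elements satisfy $\lambda'g=g\lambda$. So $\Lambda\cap g^{-1}\Lambda g$ has finitely many orbits on $T$, which means that $g$ commensurates $\Lambda$. Every pattern occurs in some component, and $q$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Compact open subgroups are commensurable, so under b) all of them are finitely generated. Then c) follows from Lemma \ref{split} and Proposition \ref{main}, 4) and 3). The implications c)$\Rightarrow$b) and d)$\Rightarrow$e) are clear, and e)$\Rightarrow$b) was recalled in the introduction.

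Assume b), with $G$ unimodular. By Proposition \ref{main}, 4), the vertex stabilizers satisfy (A) with a common $c$. For a subgroup $H$ containing $\Lambda$, the hypotheses of Lemma \ref{local} need only be checked on finitely many vertices. By Lemma \ref{comm} they hold for $H=\langle\Lambda,g_1,\dots,g_s\rangle$, with suitable $g_j$ in the commensurator of $\Lambda$. So this $H$ is dense. Form the HNN extension
\[
\Gamma=\big\langle\Lambda,t_1,\dots,t_s\ \big|\ t_j\lambda t_j^{-1}=g_j\lambda g_j^{-1}\text{ for }\lambda\in\Lambda\cap g_j^{-1}\Lambda g_j\big\rangle .
\]
It is torsion-free, and it maps onto $H$ by $t_j\mapsto g_j$. Its Bass--Serre tree $T'$ is locally finite, and $\Gamma$ is transitive on its vertices with stabilizer $\Lambda$. So $\Gamma$ acts freely and with finitely many orbits on the vertices of $T\times T'$. It therefore embeds as a cocompact lattice in $G\times\Aut T'$, which proves d).
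\end{proof}

From now on $T=T_d$ is the Cayley graph of $\Lambda_0=\langle a_1,\dots,a_d\mid a_i^2\rangle$. The base vertex $o$ is the identity, and the edge $\{v,va_i\}$ has colour $i$. The local permutation of $g\in\Aut T$ at $v$ is the permutation of colours that $g$ induces from the edges at $v$ to the edges at $gv$.

\begin{proof}[Proof of Theorem \ref{B}]
The group $U(F)$ contains the cocompact lattice $\Lambda_0$, so it is unimodular, and b)--e) are equivalent by Theorem \ref{general}. The stabilizer $W=U(F)_o$ splits with $r=0$ and $n_0=1$. If the edge entering $v$ has colour $i_0$, then $R_v$ induces $F_{i_0}$ on the children of $v$. By induction on $q$, the group $R_v$ fixes the descendant $va_{i_1}\cdots a_{i_q}$ if and only if
\begin{equation}\label{chain}
F_{i_0}\subset F_{i_1}\subset\dots\subset F_{i_q}.
\end{equation}
Here consecutive colours are distinct. If $F$ is admissible, the inclusions are strict, so $q<d$. Lemma \ref{perfect} then applies with $c=d$, and with $c=1$ if $F$ is transitive. Proposition \ref{main}, 3) gives b).

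Conversely, let $W$ be finitely generated, so that (B) holds for some $c$. Every $R_w$ is non-trivial, because some $F_j$ is non-trivial and every colour occurs below $w$. If $F_i=F_j$ with $i\ne j$, then \eqref{chain} holds along the infinite path $i,j,i,j,\dots$, contrary to (B).

Suppose next that some $F_i$ has a non-trivial abelian quotient $A$. For each $n\ge1$ pick $w\in S_n$ entered by an edge of colour $i$. The local permutation at $w$ gives a homomorphism $W_w\to F_i\to A$. Its transfer $\chi_n\colon W\to A$ is trivial on $W(n+1)$. On $R_w<W(n)$ it agrees with the original homomorphism, since the other conjugates of $R_w$ act trivially around $w$. So the $\chi_n$ are pairwise distinct continuous homomorphisms to $A$, which is impossible. Thus $F$ is admissible.

Finally let $F$ be transitive and admissible, and put $k=\delta(W/W(2))$. With $c=1$, each $E_v$ for $v\ne o$ is isomorphic to $L_2$, where $L$ is $F_1$ acting on $d-1$ points. The stabilizer in $W/W(2)$ of a neighbour of $o$ has index $d$, and it induces $L_2$ on the other $d-1$ branches of $B(o,2)$. By Schreier's formula, $\delta(L_2)\le1+d(k-1)$. Every orbit in $S_n$, $n\ge1$, has at least $d$ points. So no factor in Proposition \ref{main}, 2) vanishes, and $\delta(W)=k$.
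\end{proof}

\section{Lattices in $U(F)\times U(F')$}

The necessity in Theorem \ref{C} follows from Theorem \ref{B}. Let $F$ and $F'$ be admissible, with $F$ transitive and $F'$ primitive. Their point stabilizers are non-trivial and perfect, so $d,m\ge6$. Lemma \ref{local} with $c=1$ gives the following test, which applies to both groups.

\begin{lemma}\label{test}
Let $H<U(F)$ be vertex-transitive, with vertex stabilizers inducing $F$ on the neighbours. Root the tree at a vertex $v$, and let $v'$ be a neighbour of $v$. Suppose that the elements of $H_v$ that move no vertex of $B(v,2)$ except children of $v'$ induce a full point stabilizer of $F$ on these children. Then $H$ is dense in $U(F)$.
\end{lemma}

\begin{proof}
By conjugation the hypothesis holds at every neighbour of $v$. So $H_v$ and $U(F)_v$ induce the same group on $B(v,2)$.
\end{proof}

Let $F$ act on $\Lambda_0$ by permuting the generators. Then $\Lambda_F=\Lambda_0\rtimes F$ is a subgroup of $U(F)$ that is transitive on directed edges. We denote the reverse of a directed edge $\eps$ by $\bar\eps$.

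\begin{lemma}\label{graph}
For every $\nu\ge1$ there is a normal subgroup $N$ of finite index in $\Lambda_F$, acting freely and without inversions, with the following property. The graph $X=N\backslash T$ has no loops, and there are elements $\kappa,\theta$ of $Q=\Lambda_F/N$ and directed edges $\eps_1,\dots,\eps_\nu$ of $X$ such that:
\begin{itemize}
\item[\rm i)] $\theta^2=e$ and $Q=\langle\kappa,\theta\rangle$;
\item[\rm ii)] $\kappa$ fixes each $\eps_l$ and normally generates its stabilizer $Q_{\eps_l}\cong F_1$;
\item[\rm iii)] no two of the $3\nu$ edges $\eps_l$, $\theta\eps_l$, $\kappa^{-1}\theta\eps_l$ share a vertex, and deleting all of them leaves $X$ connected.
\end{itemize}
\end{lemma}

\begin{proof}
Let $n$ be large; ``bounded'' will mean bounded independently of $n$. Take the path from $o$ with colours
\[
1,2,\dots,d,\quad 1,2,1,2,\quad\text{followed by $n$ repetitions of }3,1,2,
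\]
and let $Y\subset T$ be the union of its $F$-translates. The group $F$ is transitive on each sphere about $o$ in $Y$, and it acts freely from radius $d$ on. In particular the vertices of degree greater than $2$ lie in $B(o,d-1)$. Define $\rho\colon\Lambda_F\to\Sym(Y)$ by letting $F$ act by restriction, and letting $a_i$ exchange the ends of each edge of $Y$ of colour $i$. Put $N=\ker\rho$, and identify $Q$ with the image of $\rho$. The group $F$ acts faithfully and fixes $o$, while $\rho(a_1)$ moves $o$. Hence $N$ acts freely and without inversions, and $X$ has no loops.

\medskip
\emph{Step 1: $Q$ contains $\Alt(Y)$.} The cycles of $\rho(a_1a_2)$ are the components of the subgraph of $Y$ with colours $1$ and $2$. All have bounded size, all but boundedly many have at most three vertices, and one has exactly five. So $\rho(a_1a_2)$ has bounded order $h$, and its sixth power is non-trivial with bounded support. By a theorem of Jordan \cite[\S3.3]{DM}, a primitive group containing such an element contains the alternating group once its degree is large enough. It remains to prove that the transitive group $Q$ is primitive.

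Take an invariant partition into at least two blocks, of size $b$, and delete the edges of $Y$ that lie inside blocks. If one vertex of a block retains an edge of colour $i$, then all vertices of that block do. So the remaining forest is a $b$-sheeted covering of a connected graph on the set of blocks. As the forest is finite, that graph is a tree, and the forest consists of $b$ copies of it. The copy containing $o$ is $F$-invariant, so it is a ball about $o$ in $Y$, of positive radius. Hence every copy has a vertex of degree $d$, and $b$ is bounded. For large $n$ the copy containing $o$, which has $|Y|/b$ vertices, then contains all vertices of degree $d$. So $b=1$.

\medskip
\emph{Step 2: the generators.} Modulo the intersection of its maximal normal subgroups, $F_1$ is a product of non-abelian simple groups. Choose $f\in F_1$ whose image in each factor has order at least $3$. Then $f$ normally generates $F_1$, and $\kappa=\rho(f)$ has boundedly many cycles of length at most $2$.

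We use the following result of Eberhard and Garzoni \cite[Theorem 1.1]{EG}. Suppose that two conjugacy classes of $\Sym(Y)$ have $c_j$ and $c_j'$ cycles of length $j$, with
\[
c_1,c_1'=o(|Y|^{2/3}),\qquad\big(c_1+\sqrt{c_2}\big)\big(c_1'+\sqrt{c_2'}\big)=o(|Y|).
\]
Then random elements of the two classes generate a group containing $\Alt(Y)$ with probability tending to $1$. Apply this to the class of $\kappa$ and to a class of involutions with at most three fixed points, taken odd if $Q=\Sym(Y)$ and even otherwise. This gives $\theta$ as in i).

\medskip
\emph{Step 3: the edges.} Since $(a_1a_2)^h\in N$, the graph $X$ has a cycle of length at most $2h$. By edge-transitivity every edge lies on one. Call two edges \emph{close} if their distance is at most $2h$. Then iii) holds provided no two of the $3\nu$ edges are close.

Let $\eps$ be a directed edge with stabilizer $\rho(F_1)$. Each edge $z\eps$, with $z$ in the centralizer $C_Q(\kappa)$, satisfies ii), and $|C_Q(\kappa)|\to\infty$ with $n$. Only boundedly many elements of $Q$ move $\eps$ close to a given edge. For $u\in\{\theta,\kappa^{-1}\theta,\theta\kappa^{-1}\theta\}$, the group $\langle\kappa,u\rangle$ has index at most $2$ in $Q$, so its centralizer is trivial. Hence $z\mapsto z^{-1}uz$ is injective on $C_Q(\kappa)$, and $uz\eps$ is close to $z\eps$ for only boundedly many $z$. So, apart from boundedly many $z$, no two of the edges $z\eps$, $\theta z\eps$, $\kappa^{-1}\theta z\eps$ are close to each other, or close to boundedly many edges chosen earlier. For large $n$ we can therefore choose $\eps_1,\dots,\eps_\nu$ one after another.
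\end{proof}

We now build a covering $Z\to X$ with monodromy group $F'$, together with an involution of $Z$ that acts differently on different sheets.

By the odd order theorem, $F'$ contains an involution $s$. Choose a point $p$ with $p'=sp\ne p$. The stabilizers $F'_p$ and $F'_{p'}$ are distinct maximal subgroups, so they generate $F'$. List the elements of $F'_{p'}$ as $\alpha_1,\dots,\alpha_\nu$, and apply Lemma \ref{graph} with this $\nu$. Call the edges $\eps_l$, $\theta\eps_l$ and their reverses \emph{marked}, and put
\[
\alpha(\eps_l)=\alpha_l,\qquad\alpha(\theta\eps_l)=s\alpha_ls,\qquad\alpha(\bar\eps)=\alpha(\eps)^{-1},
\]
with $\alpha(\eps)=e$ for unmarked $\eps$. Let $Z$ have vertex set $X\times\{1,\dots,m\}$. For each directed edge $\eps$ from $x$ to $y$ and each $j$, it has a directed edge $(\eps,j)$ from $(x,j)$ to $(y,\alpha(\eps)j)$, with reverse $(\bar\eps,\alpha(\eps)j)$. We call $X\times\{j\}$ the $j$-th \emph{sheet}. By iii), the monodromy group of $Z\to X$ is $\langle F'_{p'},F'_p\rangle=F'$. In particular $Z$ is connected.

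Define elements of $Q$ by
\[
\iota_p=\theta\kappa,\qquad\iota_{p'}=\kappa^{-1}\theta,\qquad\iota_j=\theta\quad(j\ne p,p'),
\]
and put $\iota(x,j)=(\iota_jx,sj)$ and $\iota(\eps,j)=(\iota_j\eps,sj)$.

\begin{lemma}
The map $\iota$ is an automorphism of $Z$ of order $2$.
\end{lemma}

\begin{proof}
It has order $2$ because $\iota_{sj}=\iota_j^{-1}$, and it respects initial vertices. It respects the reversal of $(\eps,j)$ if, with $j'=\alpha(\eps)j$,
\begin{equation}\label{rev}
\iota_{j'}\eps=\iota_j\eps\qquad\text{and}\qquad\alpha(\iota_j\eps)\,sj=sj'.
\end{equation}
Suppose first that $j'\ne j$, so that $\eps$ is marked. If $\eps$ is $\eps_l$ or $\bar\eps_l$, then $j,j'\ne p'$ and $\kappa$ fixes $\eps$. Otherwise $j,j'\ne p$ and $\kappa$ fixes $\theta\eps$. In both cases $\iota_j\eps=\iota_{j'}\eps=\theta\eps$. Since $\alpha(\theta\eps)=s\alpha(\eps)s$, we obtain \eqref{rev}.

This also shows that $\iota$ preserves the set of directed edges that change sheet. Being a bijection, it preserves the complementary set, and that is \eqref{rev} for $j'=j$.
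\end{proof}

Write $Z=C\backslash T$, where $C<N$ has index $m$, and lift $\iota$ to $t\in\Aut T$. Then $C$ has index $2$ in $\langle C,t\rangle$. Put
\[
\Gamma=N*_C\langle C,t\rangle .
\]
Its Bass--Serre tree is the barycentric subdivision of an $m$-regular tree $T'$ with vertex set $\Gamma/N$. The neighbours of the base vertex $o'=N$ are the cosets $ntN$ with $nC\in N/C$, and $N$ permutes them as the monodromy group $F'$. A vertex-transitive group whose local action is a transitive group $F'$ lies in $U(F')$ for a suitable legal colouring \cite[Proposition 3.2.2]{BM1}. So $\Gamma$ maps to $U(F')$.

The group $\Gamma$ also acts on $T$, through $H=\langle N,t\rangle$. If a vertex $v$ lies over sheet $j$, then $t$ agrees on $B(v,1)$ with a lift of $\iota_j$ to $\Lambda_F$. So $H<U(F)$. Since $\Gamma$ acts freely and with finitely many orbits on the vertices of $T\times T'$, it is a cocompact lattice in $U(F)\times U(F')$. The last two lemmas complete the proof of Theorem \ref{C}.

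\begin{lemma}
The projection $H$ is dense in $U(F)$.
\end{lemma}

\begin{proof}
Any vertex of $T$ can be moved by $N$ to lie over any sheet. So every lift of every $\iota_j$ agrees with an element of $H$ on each ball of radius $1$. The elements of $\Lambda_F$ with this property form a group, which by i) is all of $\Lambda_F$. Hence $H$ is vertex-transitive with local action $F$.

Since $F'_{p'}$ moves $p$, we can choose $l$ and $j_1\ne p$ with $\alpha_lj_1=p$. Then $j_1\ne p'$. Choose also $j_2\notin\{p,p',j_1\}$, so that $\alpha_lj_2\notin\{p,p'\}$. Let $(v,v')$ be a directed edge of $T$ over $\eps_l$, and choose $n_1,n_2\in N$ such that $n_iv$ lies over sheet $j_i$. By iii), no other edge at $v$ lies over a marked edge.

On all sheets met by $B(n_2v,1)$ we have $\iota_j=\theta$. So $tn_2$ agrees on $B(v,2)$ with a single lift $\lambda_2$ of $\theta$. In the same way $tn_1$ agrees on $B(v,2)$ with a lift $\lambda_1$ of $\theta$, except on the children of $v'$. As $n_1v'$ lies over sheet $p$, it agrees there with $\lambda_1\tilde\kappa$, where $\tilde\kappa$ is the lift of $\kappa$ that fixes $v$ and $v'$. Since $\lambda_2\lambda_1^{-1}\in N$, the element
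\[
(tn_2)^{-1}\,\lambda_2\lambda_1^{-1}\,(tn_1)
\]
lies in $H$. It acts as $\tilde\kappa$ on the children of $v'$, and trivially on the rest of $B(v,2)$. The group $H_v\cap H_{v'}$ induces a full point stabilizer on these children. By ii), the conjugates of our element under this group generate that stabilizer. Lemma \ref{test} now applies.
\end{proof}

\begin{lemma}
The projection of $\Gamma$ is dense in $U(F')$.
\end{lemma}

\begin{proof}
Identify $N$ with the fundamental group of $X$, and the neighbours of $o'$ with the sheets. Let $\gamma\in N$ be a loop that avoids the marked edges. It has trivial monodromy, so it fixes every neighbour $ntN$ of $o'$. It acts around that neighbour as $t^{-1}n^{-1}\gamma nt$ acts around $o'$.

If $ntN$ corresponds to sheet $j$, then $n^{-1}\gamma n\in C$ is represented by the loop $\gamma\times\{j\}$ in $Z$. Its conjugate by $t$ is represented by $\iota(\gamma\times\{j\})$, which projects to the loop $\iota_j\gamma$ in $X$. Therefore $\gamma$ acts around the $j$-th neighbour through the monodromy of $\iota_j\gamma$, up to identifications that do not depend on $\gamma$. For $j\ne p,p'$ this action is trivial, since $\theta$ preserves the set of marked edges.

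By iii), we can choose $\gamma$ to pass once through $\kappa^{-1}\theta\eps_l$ and otherwise to avoid all $3\nu$ edges. The edges that $\iota_p=\theta\kappa$ sends to marked edges are the $\kappa^{-1}\theta\eps_i$, the $\eps_i$ and their reverses. So $\eps_l$ is the only marked edge of $\iota_p\gamma$, and this loop has monodromy $\alpha_l$.

Let $K<N$ consist of the elements that move no vertex of $B(o',2)$ except children of the neighbours $p$ and $p'$. We have shown that $K$ induces a full point stabilizer of $F'$ on the children of $p$. Choose $g\in N$ that fixes the neighbour $p$ and moves $p'$. On $B(o',2)$, the group $[K,gKg^{-1}]$ moves only children of $p$. It still induces the full point stabilizer there, because that group is perfect. Lemma \ref{test} now applies.
\end{proof}

\end{document}
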